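\documentclass{article}
\usepackage{amsfonts,amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\R}{\mathbb{R}}

\title{Whole runs under conditioning,\\ in nearly linear time. The real case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Independent real random variables with arbitrary, possibly different, laws are
conditioned on a rare event for their sum. We give one particle scheme which
simulates all $n$ steps of the conditioned walk, and which estimates the
probability of the event without bias and with bounded relative variance. Its
cost is $n(\log n)^{O(1)}$ for every tail event of probability at least
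$n^{-O(1)}$, with no assumption on the laws. The same bound holds for large
deviations under Cram\'er's condition, and for every threshold when the summands
are weighted fair coins or uniform variables. Point conditioning is also
treated. As a consequence, the solutions of a knapsack inequality in $n$
variables can be counted to relative error $\varepsilon$ in time
$\widetilde O(n\varepsilon^{-2})$. This is optimal in $n$ up to logarithms; the
best earlier bound known to us is $\widetilde O(n^{3/2}\varepsilon^{-2})$. The
proof turns the entropy inequality behind the Gibbs conditional principle into a
variance bound.
\end{abstract}

\section{Introduction and notation}

\subsection{Context and scope}

Let $X_1,\dots,X_n$ be independent real random variables with sum $S$. This
paper deals with two tasks attached to a rare event such as $(S\ge s)$ or
$(S=s)$. The first is to simulate the run $(X_1,\dots,X_n)$ given the event. The
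second is to compute the probability of the event with small relative error. We
ask whether about $n$ operations suffice for both, without any regularity of the
laws.

By the \textit{Gibbs conditional principle}, a short conditioned run is close to
a sample from an exponentially tilted law \cite{Csiszar,DF,DZ}. Broniatowski and
Caron \cite{BC,BC2} showed that if the tilt is updated along the path, runs of
length $k$ can be described as long as $n-k\to\infty$. Their aims were
simulation and Importance Sampling. They take i.i.d.\ summands with a density
and exponential moments, because each step relies on an Edgeworth expansion. The
extensions to extreme deviations \cite{BCao} and to unequal laws \cite{Rab} use
the same tool. The estimators with bounded relative error in rare event
simulation are also tied to a regime: see \cite{BLG} for i.i.d.\ light tails and
\cite{AK,BL} for heavy tails. For general unequal laws there is no local limit
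theorem to build on. Even when $X_i=w_i\xi_i$ with fair coins $\xi_i$, the law
of $S$ near $s$ depends on the arithmetic of the weights.

This last example is the problem of counting knapsack solutions. Polynomial
approximation schemes for it were found by Morris and Sinclair \cite{MS}, by
Dyer \cite{Dyer} and, without randomness, by Gopalan et al.\ \cite{GKM}. Li and
Shi \cite{LS} extended the deterministic method to general laws. For relative
error $\varepsilon$, Dyer's time is
$\widetilde O(n^{5/2}+n^2\varepsilon^{-2})$, and that of Gawrychowski, Markin
and Weimann \cite{GMW} is $\widetilde O(n^{5/2}\varepsilon^{-3/2})$; here
$\widetilde O$ hides logarithmic factors. The best bound known to us is
$\widetilde O(n^{3/2}\varepsilon^{-2})$, due to Feng and Jin \cite{FJ}.

We obtain a nearly linear cost with one scheme for all these situations. Suppose
that, after a tilting, plain rejection sampling would succeed with probability
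at least $e^{-\gamma}$. Rejection then costs up to $ne^{\gamma}$. Our scheme
costs $n$ times a polynomial in $\gamma$, in $\log n$ and in the spread of a
single tilted summand (Theorems \ref{main} and \ref{sampling}). These quantities
are logarithmic in the cases listed in the abstract (Theorem \ref{cases}). For
the knapsack problem the resulting number of bit operations is linear in the
input size, up to logarithms (Theorem \ref{knap}).

The scheme merges blocks of summands along a binary tree, and after each merge
it replaces the law of the block by a few weighted particles. Its ingredients
are known. The tree is that of divide-and-conquer sequential Monte Carlo
\cite{Lind}, and is also used in \cite{GMW,FJ}. The particles come from
stratified resampling of an ordered list \cite{Kit,GCW}. The strata shrink
geometrically in the tails, as do the steps of the approximations in
\cite{GKM,LS}.

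The new point is the analysis. There are about $2n$ resamplings, so one expects
that each of them needs an accuracy which is a negative power of $n$. We show
instead that the variance caused by a block is bounded by the relative entropy
between its conditioned and unconditioned laws. By the inequality which
Csisz\'ar \cite{Csiszar} used to prove the Gibbs principle, these entropies add
up to at most $\gamma$ over disjoint blocks. Logarithmic accuracy is therefore
enough at every node.

\subsection{Notation and hypotheses}

Let $n\ge2$ and $\ell:=1+\lceil\log_2n\rceil$. Let $Q_1,\dots,Q_n$ be arbitrary
probability measures on $\R$, let $Q$ be their product, and put
$S(x):=x_1+\dots+x_n$. In the applications the $Q_i$ are tilted laws. The
\textit{cost} of an algorithm is the number of arithmetic operations,
comparisons, uniform random numbers, and evaluations of the quantile functions
of the $Q_i$ and of the function $g$ below. Section 4 counts bit operations
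instead.

The conditioning is described by a Borel function $g:\R\to[0,1]$. Set
\begin{equation*}
Z:=\int g(S(x))\,Q(dx),\qquad \mathfrak P_g(dx):=Z^{-1}g(S(x))\,Q(dx).
\end{equation*}
We want to estimate $Z$ and to sample from $\mathfrak P_g$.

Fix $\lambda\ge0$. Call $g$ \textit{$\lambda$-regular} if, for every $x$, the
inequality $g\ge g(x)/e$ holds throughout at least one of the intervals
$[x,x+1/\lambda]$ and $[x-1/\lambda,x]$. For $\lambda=0$ these are half-lines.
Jumps are allowed. The main example is
\begin{equation}\label{gts}
g_{t,s}(x):=e^{-t(x-s)}1_{\{x\ge s\}},\qquad t\ge0,
\end{equation}
which is $t$-regular. Our only hypothesis is that, for some integer
$\gamma\ge\ell$,
\begin{equation}
g\text{ is }\lambda\text{-regular}\quad\text{and}\quad Z\ge e^{-\gamma}.\tag{A}
\end{equation}

The cost also involves the spread of one summand. For $\lambda>0$, let $b(u)$ be
any number such that each $Q_i$ gives mass at least $1-e^{-u}$ to some closed
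interval of length $b(u)/\lambda$. For $\lambda=0$ put $b(u):=0$.

We write $\nu(\phi):=\int\phi\,d\nu$ and
$\Ent_\nu(\phi):=\nu(\phi\log\phi)-\nu(\phi)\log\nu(\phi)$. The letter $C$
denotes absolute constants unless otherwise stated.

\bigskip

Section 2 defines the scheme and proves the general theorems. Section 3 applies
them to tail events and to point conditioning, and Section 4 to knapsack
solutions. Three lemmas used in Section 2 are proved in the Appendix.

\section{Random walks conditioned through their sum}

\subsection{Approximation of the law of the runs}

Choose an integer $p$ with $2\le p\le\gamma$, and set
\begin{equation*}
K:=100\,p^2\gamma\,\ell^2,\qquad M:=\lceil\log_2(Ke^{\gamma})\rceil,\qquad
\tau:=2^{-M}.
\end{equation*}
Note that $K\le100\gamma^5$, so that $M\le C\gamma$.

Let $\nu$ be a law on $\R$, with quantile function
$q(u):=\inf\{x:\nu((-\infty,x])\ge u\}$. Call a dyadic interval
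$J=[u,u+h)\subset[0,1)$ \textit{flat} if
\begin{equation}\label{flat}
u-Kh>0,\qquad u+(K+1)h<1,\qquad
\lambda\big[q(u+(K+1)h)-q(u-Kh)\big]\le1.
\end{equation}

\begin{center}
\begin{tabular}{|p{0.92\linewidth}|}
\hline
\textsf{Algorithm 1: Compresses a law $\nu$}\\ \hline
1. Starting from $[0,1)$, bisect every interval which is not flat and is longer
than $\tau$. Call $\mathcal J(\nu)$ the final partition.\\
2. For each $J\in\mathcal J(\nu)$ draw $U_J$ uniformly in $J$, independently.\\
3. Return $\widehat\nu:=\sum_J|J|\,\delta_{q(U_J)}$.\\ \hline
\end{tabular}
\end{center}

The next algorithm builds, for each block $I$ of consecutive indices in a binary
tree, a finitely supported probability measure $\widehat Q_I$ on $\R^I$. An atom
is stored as its weight, the sum of its coordinates, and pointers to the atoms
from which it was made.

\begin{center}
\begin{tabular}{|p{0.92\linewidth}|}
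\hline
\textsf{Algorithm 2: Builds a random measure $\widehat Q$ on $\R^n$}\\ \hline
1. For each $i$, compress $Q_i$ into $\widehat Q_{\{i\}}$.\\
2. Group the current blocks in consecutive pairs. If their number is odd, the
last one forms a group alone.\\
3. For each group $I=I'\cup I''$, list the atoms of
$\widehat Q_{I'}\otimes\widehat Q_{I''}$ in increasing order of their sums. Let
$\nu_I$ be the law of the sum.\\
4. Compress $\nu_I$. Each $U_J$ selects an entry of the list through the
cumulated weights. Keep this entry with weight $|J|$. This gives
$\widehat Q_I$.\\
5. Repeat Steps 2--4 until one block is left. Return its measure $\widehat Q$.\\
\hline
\end{tabular}
\end{center}

There are $\ell$ generations of blocks, Step 1 included. Any atom of
$\widehat Q$ can be written out as a vector in $O(n)$ operations. Put
\begin{equation*}
\widehat Z:=\int g(S(x))\,\widehat Q(dx).
\end{equation*}

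\begin{theorem}\label{main}
Let $Q_1,\dots,Q_n$ be arbitrary laws on $\R$.

(i) $E\widehat Q=Q$. In particular $E\widehat Z=Z$.

(ii) Under (A),
\begin{equation*}
\Var\widehat Z\le\tfrac12Z^2\qquad\text{and}\qquad E\widehat Z^{\,p}\le2(2Z)^p.
\end{equation*}

(iii) With $b:=b(20\gamma)$, the expected cost of $\widehat Q$ and $\widehat Z$
is at most
\begin{equation*}
C\,n\,p^4\gamma^5\ell^4\,(1+b^2\gamma\ell).
\end{equation*}
\end{theorem}

\begin{proof}
(i) The mean of $\sum_J|J|\delta_{U_J}$ is Lebesgue measure on $[0,1)$. Hence
$E\widehat Q_{\{i\}}=Q_i$, and the conditional mean of $\widehat Q_I$ given
$\widehat Q_{I'}$ and $\widehat Q_{I''}$ is their product. These two measures
are built from disjoint sets of random numbers, so they are independent. By
induction $E\widehat Q_I=\bigotimes_{i\in I}Q_i$.

(ii) At any moment the indices are divided into blocks, each carrying a
probability measure for its sum. Denote these measures by $\nu_1,\dots,\nu_N$,
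and call
\begin{equation*}
z:=(\nu_1*\dots*\nu_N)(g)
\end{equation*}
the current value. It starts at $Z$ and ends at $\widehat Z$. Merging two blocks
does not change it, so only the compressions matter.

Given the past, the compressions of one generation are independent. We may
therefore perform them one at a time, in a uniformly random order. Condition on
the state at which $j$ of them remain to be done, and put $Y:=z+Z$. For each
current block $i$, let $\rho_i$ be the convolution of the current measures of
the other blocks, and
\begin{equation*}
\phi_i(x):=\int g(x+y)\,\rho_i(dy).
\end{equation*}
Then $\nu_i(\phi_i)=z$. By Lemma \ref{entropy}, the inequality
$z\log(Z/z)\le Z$, and (A),
\begin{equation}\label{budget}
\sum_i\Ent_{\nu_i}(\phi_i)\le z\log\frac1z\le z\log\frac1Z+Z\le\gamma Y.
\end{equation}
So the numbers $\kappa_i:=\Ent_{\nu_i}(\phi_i)/(\gamma Y)$ are nonnegative and
have sum at most $1$.

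Suppose that block $i$ is compressed next. The value becomes
$z'=\widehat\nu_i(\phi_i)$. Since $\tau\le Z/K$, Lemma \ref{onestep} shows that
$z'-z$ is a sum of independent centered variables $\Delta_J$ with
\begin{equation*}
|\Delta_J|\le\frac{eY}{K},\qquad
\sum_JE\Delta_J^2\le\frac{2e\gamma Y^2}{K}\,\kappa_i.
\end{equation*}
Let $2\le r\le p$, so that $|r\Delta_J/Y|\le1$. Use $1+x\le e^x$, and then
$e^x\le1+x+x^2$ for $|x|\le1$. This gives
\begin{equation*}
E(z'+Z)^r\le Y^r\,E\exp\frac{r(z'-z)}{Y}\le Y^re^{\alpha\kappa_i}
\le Y^r(1+2\alpha\kappa_i),
\end{equation*}
where $\alpha:=2ep^2\gamma/K=e/(50\ell^2)\le1$. The index $i$ is uniform among
the $j$ remaining blocks. Averaging over it, we get
\begin{equation}\label{step}
E(z'+Z)^r\le(z+Z)^r\Big(1+\frac{2\alpha}{j}\Big).
\end{equation}

Now iterate (\ref{step}). In one generation the terms $1/j$ add up to at most
$1+\log n\le\ell$, and there are $\ell$ generations. Therefore
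\begin{equation*}
E(\widehat Z+Z)^r\le(2Z)^re^{2\alpha\ell^2}=(2Z)^re^{e/25}\le\tfrac98(2Z)^r.
\end{equation*}
For $r=2$ the left side equals $4Z^2+\Var\widehat Z$, which gives the first
bound. The case $r=p$ gives the second.

(iii) Let $N_I\le1/\tau$ be the number of intervals in $\mathcal J(\nu_I)$,
where $\nu_{\{i\}}:=Q_i$ in Step 1. Algorithm 1 examines fewer than $2N_I$
intervals. Sorting the list of a group costs $O(MN_{I'}N_{I''})$, after which a
quantile costs $O(M)$ by binary search. The total cost is thus at most
$CM\sum_IN_I^2$.

If $\lambda=0$, Lemma \ref{size} gives $N_I\le CKM$. Let $\lambda>0$. From
$\tau\ge e^{-\gamma}/(200\gamma^5)$, $2n\le2^\gamma$ and $\gamma\ge2$ we get
$e^{-20\gamma}\le\tau^3/(2n)$. So, outside an event of $Q$-probability
$\tau^3/2$, every coordinate lies in its interval of length $b/\lambda$. Apply
Hoeffding's inequality to the coordinates projected onto these intervals. It
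gives an interval $W_I$ such that
\begin{equation*}
\lambda|W_I|=b\sqrt{2|I|\log(4/\tau^3)},\qquad
Q\Big(\sum_{i\in I}x_i\notin W_I\Big)\le\tau^3.
\end{equation*}
By (i) and Markov's inequality, $\nu_I(\R\setminus W_I)\ge\tau$ has probability
at most $\tau^2$. On this event use $N_I\le1/\tau$, and elsewhere use Lemma
\ref{size}. Then
\begin{equation*}
EN_I^2\le1+CK^2M^2(1+b^2|I|M).
\end{equation*}
There are $O(n)$ blocks and $\sum_I|I|\le n\ell$. In both cases the expected
cost is at most $CnK^2M^3(1+b^2M\ell)$, as claimed.
\end{proof}

\begin{remark}
The random order is only a device of the proof. It is needed because the
functions $\phi_i$ change after each compression, whereas (\ref{budget})
compares the blocks at one fixed moment.
\end{remark}

\begin{remark}
Algorithm 2 does not use $g$. The same measure $\widehat Q$ satisfies (ii) for
every $g$ which obeys (A). With $\lambda=0$, for example, it estimates each tail
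probability of $S$, on either side, down to the level $e^{-\gamma}$.
\end{remark}

\subsection{Sampling under the approximation}

To obtain a path, we accept a run of Algorithm 2 with probability proportional
to $\widehat Z$ and then select an atom. This device is used in ensemble
rejection sampling \cite{DDR}. The moment bound of Theorem \ref{main} replaces
the sure bound on $\widehat Z$ which is needed there.

\begin{center}
\begin{tabular}{|p{0.92\linewidth}|}
\hline
\textsf{Algorithm 3: Simulates a whole conditioned run}\\ \hline
1. Compute $8p$ independent averages, each of $8$ copies of $\widehat Z$. Let
$\zeta$ be $8$ times their median.\\
2. Run Algorithm 2 afresh, and accept with probability
$\min(1,\widehat Z/\zeta)$. Repeat until acceptance, at most $24p$ times.\\
3. Return an atom drawn from $g(S(x))\widehat Q(dx)/\widehat Z$. If $\zeta=0$ or
no run was accepted, return any vector.\\ \hline
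\end{tabular}
\end{center}

\begin{theorem}\label{sampling}
Assume (A), and let $\varepsilon,\eta\in(0,1)$.

(i) With $p=2$, the average of $\lceil2\varepsilon^{-2}\rceil$ copies of
$\widehat Z$ lies in $[(1-\varepsilon)Z,(1+\varepsilon)Z]$ with probability at
least $3/4$.

(ii) Take $p=\lceil\log_2(10/\eta)\rceil$, and increase $\gamma$ to $p$ if
necessary. Then Algorithm 3 uses at most $88p$ runs of Algorithm 2, and the law
of its output is within total variation distance $\eta$ of $\mathfrak P_g$.
\end{theorem}

\begin{proof}
Part (i) is Chebyshev's inequality. For (ii), the same inequality shows that an
average of $8$ copies leaves $[Z/2,3Z/2]$ with probability at most $1/4$. By
Hoeffding's inequality, $4Z\le\zeta\le12Z$ except with probability $e^{-p}$. Fix
such a $\zeta$.

The law of the output of one trial, restricted to acceptance, is the measure
\begin{equation*}
\sigma(dx)=\frac1\zeta\,
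E\Big[\min\Big(1,\frac{\zeta}{\widehat Z}\Big)g(S(x))\,\widehat Q(dx)\Big].
\end{equation*}
By Theorem \ref{main}(i), $(\zeta/Z)\sigma\le\mathfrak P_g$. The difference of
their masses is
\begin{equation*}
\frac{E(\widehat Z-\zeta)_+}{Z}\le\frac{E\widehat Z^{\,p}}{Z\,\zeta^{p-1}}
\le8\cdot2^{-p}.
\end{equation*}
Hence, given acceptance, the output is within distance $8\cdot2^{-p}$ of
$\mathfrak P_g$. Since $p\ge4$, a trial is accepted with probability at least
$1/24$, and all trials fail with probability at most $e^{-p}$. The three errors
add up to at most $10\cdot2^{-p}\le\eta$.
\end{proof}

\begin{remark}\label{unknown}
The value of $\gamma$ need not be known. Consider the event that an average of
$8$ copies of $\widehat Z$ is at least $4e^{-\gamma}$. By Markov's inequality
its probability is at most $1/4$ if $Z<e^{-\gamma}$. By Theorem \ref{main} it is
at least $3/4$ if $Z\ge8e^{-\gamma}$. One can therefore double $\gamma$ until
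the event occurs in a majority of repeated tests.
\end{remark}

\section{Random walks conditioned on a rare event}

Let $X_i$ have law $P_i$. When all the numbers $\Phi_i(t):=Ee^{tX_i}$ are
finite, define the tilted laws
\begin{equation*}
\pi_i^t(dx):=\frac{e^{tx}}{\Phi_i(t)}P_i(dx),\qquad
\Pi^t:=\pi_1^t\otimes\dots\otimes\pi_n^t.
\end{equation*}
The choice $t=0$ is always available.

\subsection{Conditioning on a tail event}

Take $t\ge0$, $Q=\Pi^t$, $\lambda=t$ and $g=g_{t,s}$ as in (\ref{gts}). Then
$\mathfrak P_g$ is the law of the run given $(S\ge s)$, and
\begin{equation}\label{chernoff}
P(S\ge s)=Z\,e^{-ts}\prod_{i=1}^n\Phi_i(t).
\end{equation}
Thus $1/Z$ is the factor by which Chernoff's bound overestimates the
probability. If $s$ is roughly a median of the tilted sum, this factor is
controlled by the spread of a single summand.

\begin{lemma}\label{median}
If $t>0$ and $1/4\le\Pi^t(S\ge s)\le3/4$, then $Z\ge e^{-b}/(32n)$, where
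$b:=b(\log16n)$.
\end{lemma}

\begin{proof}
Let $V$ and $V'$ be independent with law $\Pi^t$. With probability at least
$(1/4-1/16)^2>1/32$, we have $S(V')<s\le S(V)$ and all coordinates of both
vectors lie in their intervals of length $b/t$. Consider the vectors
\begin{equation*}
(V_1,\dots,V_j,V'_{j+1},\dots,V'_n),\qquad 0\le j\le n,
\end{equation*}
each of which has law $\Pi^t$. On the above event their sums pass from below $s$
to at least $s$, by steps of size at most $b/t$. So for some $j\ge1$ the sum
lies in $[s,s+b/t]$. It follows that $\Pi^t(s\le S\le s+b/t)\ge1/(32n)$, and
$g\ge e^{-b}$ on this interval.
\end{proof}

\begin{theorem}\label{cases}
Let $P(S\ge s)>0$. Consider the following cases.

(a) The laws $P_i$ are arbitrary, and $L:=\log(n/P(S\ge s))$.

(b) Each $X_i$ has a largest value, which it takes with probability at least
$\delta$. The threshold $s$ is arbitrary, and $L:=\log(n/\delta)$.

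(c) Each $X_i$ is uniform on some interval or on some finite arithmetic
progression. The threshold $s$ is arbitrary, and $L:=\log n$.

(d) The $X_i$ are i.i.d.\ and not constant, $\Phi:=\Phi_1$ is finite on a
neighborhood of $[0,t_0]$, and $s=n(\log\Phi)'(t)$ for some $t\in[0,t_0]$. Here
$L:=\log n$ and $n$ is large; constants may depend on the law and on $t_0$.

In each case there is a $t\ge0$ for which $Z\ge e^{-CL}$ and one may take
$b(u)\le C(L+u)$. Given this $t$, the probability $P(S\ge s)$ is estimated to
relative error $\varepsilon$, with confidence $3/4$, at expected cost
\begin{equation*}
O(n\,L^{13}\varepsilon^{-2}).
\end{equation*}
The law of the whole run given $(S\ge s)$ is sampled within total variation
distance $\eta$ at expected cost $O\big(n\,(L+\log(1/\eta))^{18}\big)$.
\end{theorem}

\begin{proof}
The costs follow from the bounds on $Z$ and $b$, by Theorems \ref{main} and
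\ref{sampling}. In case (a) take $t=0$. Then $Z=P(S\ge s)$ and $b=0$.

In cases (b) and (c), let $x_i^*$ be the top of the support of $P_i$. In case
(b) we have $\Phi_i(t)\ge\delta e^{tx_i^*}$, so that for every $t>0$
\begin{equation*}
\pi_i^t\big(t(x_i^*-x)>\log(1/\delta)+u\big)\le e^{-u}.
\end{equation*}
We may thus take $b(u)=\log(1/\delta)+u$. In case (c), under $\pi_i^t$ the
variable $x_i^*-X_i$ is a truncated exponential or geometric variable. It is
stochastically smaller than the untruncated one, so $t(x_i^*-X_i)>u$ has
probability at most $e^{-u}$. We may take $b(u)=u$.

If $P(S\ge s)\ge1/4$, take $t=0$. Otherwise consider
$t\mapsto\Pi^t(S\ge s)$. This function is continuous, and it tends to $1$ as
$t\to\infty$. Indeed either $s<\sum x_i^*$, or $s=\sum x_i^*$ and every $x_i^*$
is an atom. So it takes the value $1/2$, and Lemma \ref{median} applies.

In case (d) use the given $t$. The tilted laws have a uniformly bounded
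exponential moment, so we may take $b(u)=C(1+u)$. Their variances are bounded
below, and $s$ is the mean of $S$ under $\Pi^t$. By the Berry--Esseen theorem,
$\Pi^t(S\ge s)\to1/2$ uniformly in $t\in[0,t_0]$. Apply Lemma \ref{median} if
$t>0$. If $t=0$, then $Z\ge1/4$.
\end{proof}

\begin{remark}
Case (a) gives a nearly linear cost for unequal Pareto or lognormal summands
with parameters in a compact set and thresholds polynomial in $n$. It also
covers arbitrary mixtures of light and heavy tails, whenever the probability is
at least $n^{-O(1)}$. Case (c) includes the volume of a box cut by a half-space.
Case (d) includes the central, moderate and large deviation ranges, for lattice,
singular and smooth laws alike. In cases (b) and (c) the function
$t\mapsto\Pi^t(S\ge s)$ is nondecreasing, so $t$ can be found by bisection;
Section 4 gives the details for coins.
\end{remark}

\subsection{Point conditioning}

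The law of the run given $(S=s)$ is not changed by tilting. We may therefore use
any $\Pi^t$, and choose $\lambda$ separately.

\begin{corollary}\label{point}
Theorems \ref{main} and \ref{sampling} apply to the law of the run given
$(S=s)$ in each of the following cases.

(i) The summands and $s$ are integers. Take $Q=\Pi^t$, $\lambda=2$ and
$g=1_{[s-1/2,s+1/2]}$. Then $Z=\Pi^t(S=s)$.

(ii) We have $n\ge3$, and $\pi_n^t$ has a bounded unimodal density $f$ with
$f\ge\|f\|_\infty/e$ on a closed interval of length $h$. The other laws are
arbitrary. Take $Q=\pi_1^t\otimes\dots\otimes\pi_{n-1}^t$, $\lambda=2/h$ and
$g(x)=f(s-x)/\|f\|_\infty$. Then $\|f\|_\infty Z$ is the density of $S$ at $s$
under $\Pi^t$, and the last step of the run is $s$ minus the sum of the others.
\end{corollary}

\begin{proof}
Bayes' formula identifies $\mathfrak P_g$ and $Z$, so only the regularity of $g$
needs a proof. In both cases $g$ is unimodal, and $g\ge1/e$ on an interval
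$[c-1/\lambda,c+1/\lambda]$. If $x\le c$ and $x\le y\le x+1/\lambda$, then $y$
lies between $x$ and $c+1/\lambda$. Hence $g(y)\ge\min(g(x),1/e)\ge g(x)/e$. The
case $x\ge c$ is symmetric.
\end{proof}

For example, take $t$ fixed and $s$ as in case (d), with a log-concave density,
or with an integer law of span one and $s$ an integer. The local limit theorem
gives $Z\ge cn^{-1/2}$ for some $c>0$. All $n$ steps are then simulated at cost
$n(\log(n/\eta))^{O(1)}$. In general no local limit theorem is needed, since
only a lower bound on $Z$ enters and Remark \ref{unknown} finds one.

\begin{remark}
To condition on $f_1(X_1)+\dots+f_n(X_n)$, as in \cite[Section 3]{BC}, apply the
scheme to the variables $f_i(X_i)$. Then draw each $X_i$ from its law given
$f_i(X_i)$.
\end{remark}

\section{Simulation and counting of knapsack solutions}

Let $w_1,\dots,w_n\ge1$ and $T\ge0$ be integers of at most $B$ bits. Let
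$\mathcal N$ be the number of $\xi\in\{0,1\}^n$ with $\sum w_i\xi_i\le T$.

\begin{theorem}\label{knap}
A randomized algorithm returns, with probability at least $2/3$, a number in
$[(1-\varepsilon)\mathcal N,(1+\varepsilon)\mathcal N]$, using
\begin{equation*}
nB\,\varepsilon^{-2}\big(\log(nB/\varepsilon)\big)^{O(1)}
\end{equation*}
bit operations on a random access machine. A vector whose law is within total
variation distance $\eta$ of the uniform law on the solutions can be generated
in $nB(\log(nB/\eta))^{O(1)}$ expected bit operations.
\end{theorem}

\begin{proof}
Put $X_i:=-w_i\xi_i$ with fair coins $\xi_i$, and $s:=-T$. Under $\Pi^t$ the
$\xi_i$ are Bernoulli variables with parameters $\theta_i=1/(1+e^{tw_i})$. By
(\ref{chernoff}),
\begin{equation}\label{count}
\mathcal N=Z\,e^{tT}\prod_{i=1}^n(1+e^{-tw_i}).
\end{equation}
Since $\theta_i\le e^{-tw_i}$, we may take $b(u)=u$ for every $t>0$.

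\textit{Choice of the tilt.} Let $F(t):=\Pi^t(S\ge s)$. We have
$|d\theta_i/d\log t|\le tw_ie^{-tw_i}\le1$, so $F$ is $n$-Lipschitz as a
function of $\log t$. Moreover $F(t)\le F(0)+0.01$ for $t\le2^{-B}/(100n)$, and
$F(t)\ge1-ne^{-t}\ge0.99$ for $t\ge\log(100n)$.

Cover the range between these two values of $t$ by a grid of binary floating
point numbers with $O(\log n)$ significant bits, whose consecutive ratios are at
most $1+1/(100n)$. It has $O(n(B+\log n))$ points. We shall estimate $F$ at
$O(\log(nB))$ points by plain simulation. Logarithmically many samples per point
make all these estimates correct to within $0.01$, except with probability
$0.01$ (for sampling, $\eta/3$).

If the estimate of $F(0)$ is at least $0.3$, take $t=0$; then $Z\ge0.29$.
Otherwise bisect on the grid, keeping an estimate below $1/2$ at the left end
and at least $1/2$ at the right end. The search stops at two neighbors, where
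the values of $F$ differ by at most $0.01$. The right one satisfies
$0.49\le F(t)\le0.52$, and Lemma \ref{median} gives
\begin{equation*}
Z\ge\frac{1}{512\,n^2}.
\end{equation*}

\textit{Finite precision.} Let $H$ be a large multiple of $\log(n/\varepsilon)$
(for sampling, of $\log(n/\eta)$). Replace each $\theta_i$ by a multiple of
$2^{-H}$ in $[\theta_i-2^{1-H},\theta_i]$. The choice $b(u)=u$ remains valid.
The relative change of $Z$, and the change of $\mathfrak P_g$ in total
variation, are $O(n^32^{-H})$. Thus (A) holds with $\gamma=O(\log n)$.

Algorithm 2 can now be run exactly. Its sums are integers of $B+O(\log n)$ bits.
Its weights are dyadic numbers with at most $\max(2M,H)$ bits, so that many
random bits suffice for each $U_J$. The test (\ref{flat}) multiplies an integer
by a short floating point number. Each operation therefore takes $B$ times a
polylogarithmic number of bit operations.

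Finally, evaluate $g$ to within $2^{-H}$. This changes $\widehat Z/Z$ by
$O(n^22^{-H})$, and the law of a trial of Algorithm 3 by the same order. Since
$e^{tT}Z\le2^n$, we have $tT=O(n)$. So the explicit factor in (\ref{count}) can
be computed in floating point, to relative error $\varepsilon/10$, within the
stated time.

Apply Theorem \ref{sampling} with $\varepsilon/4$ and $\eta/3$. For counting,
stop the algorithm if it exceeds $100$ times the bound on its expected cost. By
Markov's inequality the total probability of failure is at most
$0.25+0.01+0.01<1/3$.
\end{proof}

\begin{remark}
The exponent of $n$ cannot be lowered. If all weights equal $1$ and $T=n$, then
changing one weight to $n+1$ halves $\mathcal N$. An algorithm with
$\varepsilon<1/3$ must therefore read a positive fraction of the weights.
\end{remark}

\section{Conclusion}

A random walk conditioned on a rare event for its sum can be simulated over its
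whole length, and the probability of the event can be estimated, without an
Edgeworth expansion or a local limit theorem. In a wide range of cases,
including all knapsack instances, the cost is linear in $n$ up to logarithms.

The result has limits. The powers of the logarithms are large, and we make no
claim about practical speed. For regular i.i.d.\ laws the specialized estimators
of \cite{BLG,BL} remain preferable. For Weibull-type tails in the large
deviation range only case (a) applies, and it gives a polynomial cost which is
not nearly linear. The sampler is approximate, although its cost is only
polylogarithmic in $1/\eta$. Lastly, the compression uses the order of the real
line. Inequality (\ref{budget}) does not, and it would be interesting to reach a
nearly linear cost under several simultaneous constraints.

\appendix

\section{Three lemmas on conditioning and compression}

The first lemma is the superadditivity of relative entropy, as used in
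\cite{Csiszar}.

\begin{lemma}\label{entropy}
Let $\nu$ be the product of probability measures $\nu_1,\dots,\nu_N$, and let
$G$ be measurable with values in $[0,1]$. Put $z:=\nu(G)$, and let $\phi_i(x_i)$
be the integral of $G$ over all coordinates except the $i$-th. Then
\begin{equation*}
\sum_{i=1}^N\Ent_{\nu_i}(\phi_i)\le z\log(1/z).
\end{equation*}
\end{lemma}

\begin{proof}
We may assume $z>0$. The probability measure $\mu:=G\nu/z$ has marginals
$\mu_i=\phi_i\nu_i/z$. With $D$ denoting relative entropy,
\begin{equation*}
\sum_iD(\mu_i\|\nu_i)=D(\mu\|\nu)-D(\mu\|\mu_1\otimes\dots\otimes\mu_N)
\le D(\mu\|\nu)\le\log(1/z).
\end{equation*}
Multiply by $z$, and note that $zD(\mu_i\|\nu_i)=\Ent_{\nu_i}(\phi_i)$.
\end{proof}

The second lemma bounds the variance of one compression by an entropy.

\begin{lemma}\label{onestep}
Let $\nu$ and $\rho$ be laws on $\R$, and let $g$ be $\lambda$-regular. Put
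\begin{equation*}
\phi(x):=\int g(x+y)\,\rho(dy),\qquad z:=\nu(\phi),\qquad
\beta:=\max(ez/K,\tau).
\end{equation*}
Then $\widehat\nu(\phi)-z$ is a sum of independent centered variables
$\Delta_J$, $J\in\mathcal J(\nu)$, with
\begin{equation*}
|\Delta_J|\le\beta,\qquad\sum_JE\Delta_J^2\le2\beta\,\Ent_\nu(\phi).
\end{equation*}
\end{lemma}

\begin{proof}
Let $\psi:=\phi\circ q$. We first show that
\begin{equation}\label{cell}
|J|\,\psi(v)\le\beta\qquad\text{for all }v\in J,\ v>0.
\end{equation}
If $|J|=\tau$, this holds because $\psi\le1$. Otherwise $J$ is flat. Consider
the two intervals of length $K|J|$ adjacent to $J$. By (\ref{flat}), $q$ maps
the left one into $[q(v)-1/\lambda,q(v)]$ and the right one into
$[q(v),q(v)+1/\lambda]$. For each $y$, regularity at the point $q(v)+y$ applies
to one of them, and gives
\begin{equation*}
\int_0^1g(q(u)+y)\,du\ge K|J|\,g(q(v)+y)/e.
\end{equation*}
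Integrating against $\rho$ yields $z\ge K|J|\psi(v)/e$. This proves
(\ref{cell}).

Let $m_J$ be the mean of $\psi$ on $J$, and $\Delta_J:=|J|(\psi(U_J)-m_J)$.
These variables are independent and centered, their sum is
$\widehat\nu(\phi)-z$, and $|\Delta_J|\le\beta$ by (\ref{cell}). The second
derivative of $x\log x$ is at least $|J|/\beta$ on $(0,\beta/|J|]$. By Taylor's
formula at $m_J$,
\begin{equation*}
\int_J\psi\log\psi-|J|\,m_J\log m_J\ge\frac{|J|}{2\beta}\int_J(\psi-m_J)^2
=\frac{E\Delta_J^2}{2\beta}.
\end{equation*}
When $m_J=0$ both sides vanish. Sum over $J$. Since
$\sum_J|J|m_J\log m_J\ge z\log z$ by convexity, the left sides add up to at most
$\Ent_\nu(\phi)$.
\end{proof}

The last lemma counts the particles.

\begin{lemma}\label{size}
If $\nu$ gives mass greater than $1-\tau$ to a closed interval of finite length
$R$, then $\mathcal J(\nu)$ has at most $1+M(2K+2)(1+\lambda R)$ elements.
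\end{lemma}

\begin{proof}
The number of elements is one plus the number of bisections. A bisected interval
has one of the $M$ lengths $1,1/2,\dots,2\tau$. Fix such a length $h$. At most
$2K+2$ dyadic intervals of length $h$ fail one of the first two conditions in
(\ref{flat}).

For the others, the enlarged intervals $[u-Kh,u+(K+1)h]$ lie in $[h,1-h]$, and
they cover each dyadic interval of length $h$ at most $2K+1$ times. The
increments of $q$ over them therefore add up to at most
\begin{equation*}
(2K+1)\big(q(1-\tau)-q(\tau)\big)\le(2K+1)R.
\end{equation*}
So at most $(2K+1)\lambda R$ of them fail the third condition.
\end{proof}

\end{document}
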